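\documentclass[a4paper, 11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath, amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\per}{[\beta^{\pm1}]}
\newcommand{\pow}{[\![t]\!]}
\newcommand{\lau}{(\!(t)\!)}
\newcommand{\lto}{\longrightarrow}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Cyc}{\mathrm{CycSp}}
\newcommand{\Mot}{\mathrm{Mot}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
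\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{Notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\title{On the Hochschild homology of periodic categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the degeneration conjecture of Kontsevich and Soibelman for $\Z/2$-graded dg categories: over any commutative $\Q$-algebra, the Hochschild homology of a smooth and proper $\Z/2$-graded category is projective, and its circle action is trivial. The proof lifts the category to a free $\E_\infty$-ring and obtains a Cartier isomorphism that requires neither connectivity nor boundedness.

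As consequences, we show that the Chern character of a $K$-theory class is determined by its Dennis trace, that these traces span a rational form of the subspace they generate, and that endofunctors have rational characteristic polynomials. We also show that the failure of excision in the $K$-theory of $\Q$-algebras is never carried by a dualizable motive.
\end{abstract}

\maketitle

\section*{Introduction}

For a smooth and proper variety over a field $k$ of characteristic zero, the spectral sequence from Hodge to de Rham cohomology degenerates. This classical theorem has a formulation that refers only to the category of perfect complexes. The Hochschild homology of any dg category $\cC$ over $k$ carries an action of the circle, and this action gives a spectral sequence
\begin{equation}\label{eq:hdr}\tag{$*$}
\HH_*(\cC)(\!(u)\!) \Longrightarrow \HP_*(\cC).
\end{equation}
Kontsevich and Soibelman conjectured that \eqref{eq:hdr} degenerates whenever $\cC$ is smooth and proper, for categories graded either by $\Z$ or by $\Z/2$, see \cite[\S 9.1]{KS} and \cite[\S 2.2]{KKP}. The $\Z$-graded case is a theorem of Kaledin \cite{Kal08, Kal17}, and Mathew \cite{Mat} reproved and extended it using topological Hochschild homology. The $\Z/2$-graded case is the one that covers matrix factorizations and general Fukaya categories. It is the first assertion in the noncommutative Hodge theory of \cite{KKP}, and a hypothesis in Costello's construction of categorical Gromov--Witten invariants \cite{Cos}. To our knowledge it has remained open.

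The difficulty is a familiar one for trace methods. The theorem of Land and Tamme on pullbacks \cite{LT} holds for all ring spectra, but each comparison with cyclic homology that they derive from it needs connective rings. A $\Z/2$-graded category is a category linear over $k\per$ with $|\beta|=2$, so it is unbounded in both directions. We follow the strategy of \cite{LT} in that we answer a question about classical objects by means of an auxiliary ring spectrum which is not itself classical. Our main result is the following.

\begin{mainthm}
Let $k$ be a commutative $\Q$-algebra, and let $\cC$ be a smooth and proper $\Z/2$-graded dg category over $k$. Then $\HH_0(\cC)$ and $\HH_1(\cC)$ are finitely generated projective $k$-modules, and the circle action on $\HH(\cC)$ is trivial. In particular \eqref{eq:hdr} degenerates, and with $t=u\beta$ there are non-canonical isomorphisms
\[
\HN_n(\cC)\cong \HH_n(\cC)\pow, \qquad \HP_n(\cC)\cong \HH_n(\cC)\lau .
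\]
\end{mainthm}

\begin{rem*}
All Hochschild invariants here are formed relative to $k\per$. Extension of scalars to $k\per$ gives the corresponding statements for categories graded by $\Z$ or by $\Z/2d$. Smoothness and properness are both needed: Efimov has disproved the versions of the conjecture in which only one of them is assumed \cite{Efi20}.
\end{rem*}

There have been two kinds of approaches to the conjecture. The \emph{first} is geometric. For the matrix factorizations of a function with proper critical locus, the Hochschild complex is a twisted de Rham complex \cite{Efi18}, and degeneration is a theorem of Barannikov--Kontsevich, Sabbah \cite{Sab}, and Ogus--Vologodsky \cite{OV}. This says nothing about a category given without a geometric model.

The \emph{second} is reduction modulo $p$ in the manner of Deligne and Illusie \cite{DI}. It underlies the proofs in \cite{Kal17, Mat, KKM}. These use either a bound on the degrees in which Hochschild homology is non-zero, or a well-behaved lift of the ground ring to the sphere spectrum. In the periodic case there is no such bound, and the obvious lift $\bS\per$ is only an $\E_2$-ring. We also argue modulo $p$, but with a different lift.

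\medskip

Our method gives more than an equality of dimensions, because the Cartier isomorphism we construct is compatible with functors and with the cyclotomic trace. Write $\ch\colon K_n(\cC)\to \HN_n(\cC)$ for the Goodwillie--Jones Chern character, and $\tr\colon K_n(\cC)\to \HH_n(\cC)$ for the Dennis trace, which is its leading term.

\begin{introthm}\label{thmA}
Let $\cC$ be a smooth and proper $\Z/2$-graded dg category over a field $k$ of characteristic zero, and let $n$ be an integer.
\begin{enumerate}
\item If $x\in K_n(\cC)$ has $\tr(x)=0$, then $\ch(x)=0$.
\item Let $V\subseteq \HH_n(\cC)$ be the $\Q$-span of the image of $\tr$. Then $V\otimes_\Q k\to \HH_n(\cC)$ is injective. In particular, $V$ is finite-dimensional over $\Q$.
\end{enumerate}
\end{introthm}

\begin{introthm}\label{thmB}
Let $\Phi\colon \cC\to\cD$ be a functor of smooth and proper $\Z/2$-graded dg categories over a field $k$ of characteristic zero.
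\begin{enumerate}
\item The cokernel of $\HN_n(\cC)\to\HN_n(\cD)$ is free over $k\pow$. In other words, $\Phi$ is strict for the Hodge filtration.
\item If $\cD=\cC$, then the characteristic polynomials of $\Phi$ on $\HH_n(\cC)$ and on $\HP_n(\cC)$ agree and have rational coefficients, for each $n$ separately.
\end{enumerate}
\end{introthm}

For varieties these statements come from Betti cohomology and Hodge symmetry. For categories they are among the predictions of \cite{KKP} and of Blanc's lattice conjecture \cite{Bla}. We do not construct a Betti lattice, and we do not prove these conjectures in full.

Finally, the argument applies to localizing motives which need not come from a smooth and proper category. Together with \cite{LT}, this gives a restriction on how excision can fail.

\begin{introthm}\label{thmC}
The circle action on the Hochschild homology of a dualizable localizing motive over $\Q$ is trivial. Consequently, if the total fibre of the motives of a Milnor square of $\Q$-algebras is dualizable, then $K$-theory sends this square to a pullback.
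\end{introthm}

We close with an outline of the proof of the Main Theorem for $k=\Q$. The ring $\Q\per$ is the rationalization of
\[
A=\bS\{x\}[x^{-1}],
\]
where $\bS\{x\}$ is the free $\E_\infty$-ring on a class of degree $2$. By compactness, $\cC$ is defined over $A[1/N]$ for some $N$. Let $p$ be a prime not dividing $N$, and put $R=\Z[1/N]\per$. The cyclotomic Frobenius shows that the $C_p$-Tate construction on Hochschild homology over $R$ is the base change of $\THH$ along a map $\THH(A)\to R^{tC_p}$. Such a map is a loop in the space of maps $A\to R^{tC_p}$. Since $A$ is free and $R^{tC_p}$ has no odd homotopy, every such loop is contractible. Hence $\HP$ modulo $p$ is a base change of $\HH$, and the two have the same rank. We never need to know the homotopy groups of $A$ or $\THH(A)$.

Several ingredients are borrowed. Spreading out over a localization of the sphere, and inverting the Frobenius on dualizable objects, are taken from \cite{AMN, Mat, KKM}. Testing $\THH$ against even rings is the idea behind the even filtration of \cite{HRW}. The passage from fields to general $\Q$-algebras follows Deligne \cite{Del}. The new step is the use of a free $\E_\infty$-ring as the base, together with Lemma~\ref{lem:loops}.

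\section{The main theorem}

\begin{Notation}\label{not:main}
For an $\E_\infty$-ring $R$, let $\Cat^R$ be the symmetric monoidal $\infty$-category of small, stable, idempotent complete $R$-linear $\infty$-categories. We call its dualizable objects \emph{saturated}. These are the smooth and proper ones.

We write $\T$ for the circle group and $\Cyc$ for cyclotomic spectra in the sense of \cite{NS}, with no boundedness condition. Topological Hochschild homology is a symmetric monoidal functor $\Cat^R\to \Mod_{\THH(R)}(\Cyc)$, see \cite[\S 3]{AMN}. The relative Hochschild homology
\[
\HH(\cC/R)=\THH(\cC)\otimes_{\THH(R)}R
\]
is an $R$-module with $\T$-action. It commutes with base change in $R$, and its underlying module is perfect if $\cC$ is saturated. We put $\HN=\HH^{h\T}$ and $\HP=\HH^{t\T}$.

For a commutative ring $S$, let $S\per$ be the $\E_\infty$-ring defined by the commutative dg algebra of Laurent polynomials with $|\beta|=2$ and zero differential. A $\Z/2$-graded dg category over $S$ is a dg category over $S\per$, and its perfect modules form an object of $\Cat^{S\per}$. The invariants above then agree with those computed from the Hochschild complex, see \cite{Hoy}.
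\end{Notation}

Let $R=S\per$ with the trivial $\T$-action, let $u\in\pi_{-2}\Z^{h\T}$ be the standard generator, and put $t=u\beta$. Then $\pi_*R^{h\T}=S\pow\per$. For an $R$-module $M$ with $\T$-action, the module $M^{h\T}$ is $t$-complete, and
\[
M^{h\T}/t\simeq M, \qquad M^{t\T}\simeq M^{h\T}[t^{-1}].
\]
For a prime $p$ we have $R^{tC_p}\simeq R^{t\T}/p$ as $R^{t\T}$-modules. If $S$ is torsion-free, it follows that
\begin{equation}\label{eq:tate}
\pi_*R^{tC_p}=(S/p)\lau\per ,
\end{equation}
which is concentrated in even degrees.

We call an $R$-module \emph{free of rank $h$} if it is a sum of $h$ modules, each equivalent to $R$ or $\Sigma R$. If $S$ is a field, we write $\dim M=\dim_S\pi_0M+\dim_S\pi_1M$. In the same way, $\dim M^{t\T}$ denotes the dimension of $\pi_0\oplus\pi_1$ over $S\lau$.

We start with two lemmas on circle actions. The first is the periodic form of an observation in \cite{AMN}.

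\begin{lemma}\label{lem:kunneth}
Let $S$ be a regular noetherian ring of finite dimension, and let $R=S\per$. Let $M$ be an $R$-module with $\T$-action whose underlying module is perfect. Then $M^{h\T}$ is a perfect $R^{h\T}$-module, and $M$ lies in the thick subcategory generated by $R$ with the trivial action. Consequently
\[
M^{h\T}\otimes_{R^{h\T}}R^{tC_p}\simeq M^{tC_p},
\]
and on such modules the functor $(-)^{tC_p}$ with values in $\Mod(R^{tC_p})$ is symmetric monoidal.
\end{lemma}

\begin{proof}
The group $\pi_nM^{h\T}$ is derived $t$-complete. Its reduction modulo $t$ embeds in the finitely generated $S$-module $\pi_nM$, so it is finitely generated over $S\pow$. This ring is regular of finite dimension. Hence $\pi_*M^{h\T}$ has a finite resolution by finitely generated projective $\pi_*R^{h\T}$-modules, and $M^{h\T}$ is perfect.

The counit $R\otimes_{R^{h\T}}M^{h\T}\to M$ is an equivalence, since on underlying modules it is $M^{h\T}/t\simeq M$. So $M$ lies in the thick subcategory generated by $R$. The last two assertions say that certain natural maps between exact functors are equivalences, and both hold for $M=R$.
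\end{proof}

\begin{dfn}
An $S\per$-module $M$ with $\T$-action is \emph{degenerate} if $\pi_*M^{h\T}\to\pi_*M$ is surjective. Equivalently, $t$ acts injectively on $\pi_*M^{h\T}$.
\end{dfn}

\begin{lemma}\label{lem:criteria}
Let $M$ be an $S\per$-module with $\T$-action.
\begin{enumerate}
\item If $M$ is degenerate and $\pi_0M$, $\pi_1M$ are projective over $S$, then the action is trivial.
\item If $S$ is a field and $\dim M<\infty$, then $\dim M^{t\T}\leq \dim M$. Equality holds if and only if $M$ is degenerate.
\item Let $M\to M_i$ be a family of equivariant $S\per$-linear maps to degenerate modules. If $\pi_*M\to\prod_i\pi_*M_i$ is injective, then $M$ is degenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the underlying module of $M$ is a retract of a sum of shifts of $S\per$. A section of $\pi_*M^{h\T}\to\pi_*M$ is therefore induced by a module map $M\to M^{h\T}$. Its adjoint is an equivariant equivalence from $M$ with the trivial action to $M$.

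For (ii), put $Q=\pi_0M^{h\T}\oplus\pi_1M^{h\T}$. This is a finitely generated $S\pow$-module by Lemma~\ref{lem:kunneth}. Let $Q[t]$ be the kernel of $t$ on $Q$. The exact sequence
\[
0\lto Q/t\lto\pi_0M\oplus\pi_1M\lto Q[t]\lto0
\]
gives $\dim M=\operatorname{rank}Q+2\dim Q[t]$, and $\operatorname{rank}Q=\dim M^{t\T}$.

For (iii), consider the natural boundary maps $\delta_r\colon\pi_*(M^{h\T}/t^r)\to\pi_{*-1}M$ of the cofibre sequences $M\to M^{h\T}/t^{r+1}\to M^{h\T}/t^r$. If $t$ is injective on $\pi_*M^{h\T}$, they all vanish. Conversely, if they all vanish, then $M$ is degenerate because $M^{h\T}=\lim_r M^{h\T}/t^r$. Since the $\delta_r$ vanish for every $M_i$, they vanish for $M$.
\end{proof}

We now introduce the ring spectra to which we lift.

\begin{dfn}
A \emph{chart} is an integral domain $S$ together with an \'etale map $\Z[y_1,\dots,y_m]\to S$. Let $\bS\{y\}$ be the free $\E_\infty$-ring on classes $y_1,\dots,y_m$ of degree $0$, so that $\pi_0\bS\{y\}=\Z[y_1,\dots,y_m]$. Let $A^0_S$ be the \'etale $\bS\{y\}$-algebra with $\pi_0A^0_S=S$, see \cite[Theorem~7.5.0.6]{HA}. We define
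\[
A_S=A^0_S\otimes\bS\{x\}[x^{-1}], \qquad |x|=2.
\]
The truncation $A^0_S\to S$ and the assignment $x\mapsto\beta$ define a map of $\E_\infty$-rings $f\colon A_S\to S\per$.
\end{dfn}

Free $\E_\infty$-algebras over $\Q$ on even classes are polynomial, so $f$ is a rational equivalence. For $0\neq s\in S$, the ring $S[1/s]$ is again a chart, and $A_{S[1/s]}=A_S[1/s]$.

For an $\E_\infty$-ring $A$ we have $\THH(A)\simeq S^1\otimes A$ in $\E_\infty$-rings \cite[Proposition~IV.2.2]{NS}. We write $\iota\colon A\to\THH(A)$ and $\epsilon\colon\THH(A)\to A$ for the maps induced by the base point and by $S^1\to *$.

\begin{lemma}\label{lem:loops}
Let $S$ be a chart, and let $T$ be an $\E_\infty$-ring with $\pi_1T=\pi_3T=0$. Then every map of $\E_\infty$-rings $\psi\colon\THH(A_S)\to T$ is homotopic to $\psi\iota\epsilon$ as a map of $\E_\infty$-rings.
\end{lemma}

\begin{proof}
The map $\psi$ is a loop in the space $\Map(A_S,T)$ of $\E_\infty$-maps, and $\psi\iota\epsilon$ is the constant loop at its base point. So it is enough to see that all fundamental groups of
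\[
\Map(A_S,T)=\Map(A_S^0,T)\times\Map(\bS\{x\}[x^{-1}],T)
\]
vanish. The second factor is a union of components of $\Omega^{\infty+2}T$, so its fundamental groups are $\pi_3T$. The first factor maps to $\Map(\bS\{y\},T)=(\Omega^\infty T)^m$. The fibres of this map are discrete because $A_S^0$ is \'etale over $\bS\{y\}$, see \cite[Corollary~7.5.4.6]{HA}. Its fundamental groups therefore embed in $(\pi_1T)^m$.
\end{proof}

Every $\E_\infty$-ring $R$ has a natural Tate-valued Frobenius $\phi\colon R\to R^{tC_p}$. It is the composite $\epsilon^{tC_p}\circ\varphi\circ\iota$, where $\varphi$ is the cyclotomic Frobenius of $\THH(R)$ \cite[Corollary~IV.2.4]{NS}. For a discrete ring $S$ it induces the map $S\to S/p$, $a\mapsto a^p$, on $\pi_0$ \cite[Example~IV.1.2]{NS}. By naturality, the same formula describes $\phi$ on $\pi_0(S\per)=S$.

\begin{thm}[Cartier isomorphism]\label{thm:cartier}
Let $S$ be a chart, $A=A_S$, $R=S\per$, and let $p$ be a prime. Let $X$ be a dualizable $\THH(A)$-module in $\Cyc$, and put $M=X\otimes_{\THH(A)}R$. Then there is an $R^{tC_p}$-linear equivalence
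\[
M\otimes_{R,\phi}R^{tC_p}\overset{\simeq}{\lto}M^{tC_p},
\]
natural in $X$. Its composite with $X\to M\to M\otimes_{R,\phi}R^{tC_p}$ is the map $X\xrightarrow{\varphi}X^{tC_p}\to M^{tC_p}$.
\end{thm}

\begin{proof}
Write $T=R^{tC_p}$, and let $\psi\colon\THH(A)\to T$ be the composite $(f\epsilon)^{tC_p}\circ\varphi$. Consider the following two functors from $\Mod_{\THH(A)}(\Cyc)$ to $\Mod(T)$:
\[
F_1(X)=X\otimes_{\THH(A),\psi}T, \qquad F_2(X)=(X\otimes_{\THH(A)}R)^{tC_p}.
\]
The cyclotomic Frobenius is a lax symmetric monoidal transformation \cite[\S IV.2]{NS}. Hence so is $X\to X^{tC_p}\to F_2(X)$, and on the unit object this map is $\psi$. Extending scalars gives a lax symmetric monoidal transformation $c\colon F_1\to F_2$.

The functor $F_1$ is symmetric monoidal. If $X$ is dualizable, then the underlying $R$-module of $X\otimes_{\THH(A)}R$ is perfect. So by Lemma~\ref{lem:kunneth}, $F_2$ is symmetric monoidal on the subcategory of dualizable objects. A monoidal transformation between symmetric monoidal functors is invertible on dualizable objects: the inverse of $c_X$ is the dual of $c_{X^\vee}$. Thus $c_X$ is an equivalence.

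By \eqref{eq:tate}, Lemma~\ref{lem:loops} applies to $T$. We have $\psi\iota\simeq\phi f$ by naturality of the Tate-valued Frobenius. So we may fix a homotopy $\psi\simeq\phi f\epsilon$ of $\E_\infty$-maps. It identifies $F_1(X)$ with $M\otimes_{R,\phi}T$, naturally in $X$ and compatibly with the maps from $X$. The last assertion holds by the construction of $c$.
\end{proof}

\begin{rem}
We do not claim that the homotopy $\psi\simeq\phi f\epsilon$ is $\T$-equivariant, and nothing below needs this. The circle action that we want to control enters only through the target $M^{tC_p}$.
\end{rem}

\begin{prop}\label{prop:chart}
In the situation of Theorem~\ref{thm:cartier}, assume that the underlying $R$-module of $M$ is free. Then the $\T$-action on $M$ is trivial.
\end{prop}

\begin{proof}
Let $h$ be the rank of $M$. Let $\kappa$ be the residue field of a maximal ideal of $S$. It is a finite field, of characteristic $p$ say. By Lemma~\ref{lem:kunneth} there are equivalences of $R^{t\T}$-modules
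\[
M^{tC_p}\simeq M^{t\T}/p\simeq(M\otimes_SS/p)^{t\T}.
\]
Theorem~\ref{thm:cartier} shows that $\pi_0\oplus\pi_1$ of this spectrum is free of rank $h$ over $(S/p)\lau$. In particular it is flat over $S/p$.

The ring $S/p$ is regular, so $\kappa$ is a perfect $S/p$-module, and $-\otimes_{S/p}\kappa$ commutes with the Tate construction. It follows that
\[
\dim(M\otimes_S\kappa)^{t\T}=h=\dim(M\otimes_S\kappa).
\]
By Lemma~\ref{lem:criteria}(ii), $M\otimes_S\kappa$ is degenerate.

The ring $S$ is reduced and Jacobson, and $M$ is free. So $\pi_*M$ injects into the product of the groups $\pi_*(M\otimes_S\kappa)$ over all maximal ideals. We conclude by Lemma~\ref{lem:criteria}(iii) and (i).
\end{proof}

Next we show that every saturated category in characteristic zero lives on a chart.

\begin{lemma}\label{lem:spread}
Let $k$ be a field of characteristic zero. Suppose given finitely many saturated $k\per$-linear categories, functors between them, classes in their $K$-groups, and elements of $k$. Then there is a chart $S\subseteq k$ which contains these elements and has the following properties.
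\begin{enumerate}
\item The categories, functors, and classes are obtained by base change along $A_S\to k\per$ from saturated $A_S$-linear categories, functors between those, and classes in their $K$-groups.
\item For each of these $A_S$-linear categories, the Hochschild homology of its base change to $S\per$ is free.
\end{enumerate}
Both properties persist when a non-zero element of $S$ is inverted.
\end{lemma}

\begin{proof}
The ring $k\per$ is the filtered colimit of the rings $(S\otimes\Q)\per$, where $S$ runs through the finitely generated subrings of $k$ containing the given elements. By Proposition~\ref{prop:descend}, the data are defined over one of them. Choose a transcendence basis $y_1,\dots,y_m\in S$ of the fraction field of $S$. The map $\Z[y_1,\dots,y_m]\to S$ is \'etale at the generic point, so after inverting an element $S$ is a chart.

Now $(S\otimes\Q)\per\simeq\colim_NA_S[1/N]$. A second application of Proposition~\ref{prop:descend} gives (i), after replacing $S$ by $S[1/N]$. The homotopy groups of a perfect $S\per$-module are finitely generated over $S$, so they become free after inverting one more element. This gives (ii).
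\end{proof}

\begin{prop}\label{prop:field}
The Main Theorem holds if $k$ is a field.
\end{prop}

\begin{proof}
Choose a chart $S$ and a saturated $A_S$-linear model $\cC_A$ of $\cC$ as in Lemma~\ref{lem:spread}. Then $X=\THH(\cC_A)$ is a dualizable $\THH(A_S)$-module, and $M=X\otimes_{\THH(A_S)}S\per$ is free. By Proposition~\ref{prop:chart} the action on $M$ is trivial. Hence so is the action on $\HH(\cC/k\per)\simeq M\otimes_Sk$.
\end{proof}

To treat families we need a substitute for the nilinvariance of periodic cyclic homology. The usual proof of nilinvariance uses connectivity, whereas the following statement does not.

\begin{lemma}\label{lem:crystal}
Let $k$ be a field of characteristic zero, and let $\Lambda$ be an artinian local $k$-algebra with residue field $k$. Let $\cC$ be a $\Lambda\per$-linear category, $M=\HH(\cC/\Lambda\per)$, and $M_0=k\otimes_\Lambda M$. Then $M^{t\T}\simeq\Lambda\otimes_kM_0^{t\T}$ as $k\per^{t\T}$-modules.
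\end{lemma}

\begin{proof}
Put $Z=\HH(\Lambda/k)$ and $X=\HH(\cC/k\per)$. Then $X$ is an equivariant $Z$-module, with $M\simeq X\otimes_Z\Lambda$ and $M_0\simeq X\otimes_Zk$.

The algebra $Z$ is the realization of the cyclic commutative ring $[n]\mapsto\Lambda^{\otimes(n+1)}$. The powers of the maximal ideals of these rings define a filtration $F^w$ of $Z$ by equivariant modules. Choose $r\geq1$ such that the $r$-th power of the maximal ideal of $\Lambda$ is zero. Then $Z\to\Lambda$ factors through $Z/F^r$. With $Y=X\otimes_ZZ/F^r$ we obtain equivariant maps $Y\to M\to M_0$.

The quotient $W=F^w/F^{w+1}$ is the weight $w$ part of the Hochschild homology of the graded ring $\operatorname{gr}\Lambda$, and $Z$ acts on it through $k$. For $w>0$, Connes' periodicity operator vanishes on the weight $w$ part of cyclic homology, by a theorem of Goodwillie, see \cite[Theorem~4.1.13]{Lod}. By Connes' exact sequence, the kernel of the operator $B$ on $\pi_*W$ then equals its image. So $\pi_*W$ is free over the exterior algebra $\pi_*k[\T]$, and $W$ is a sum of shifts of $k[\T]$. Therefore $X\otimes_ZW\simeq M_0\otimes_kW$ has an induced action, and its Tate construction vanishes. We conclude that $Y^{t\T}\to M_0^{t\T}$ is an equivalence.

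For a $\Lambda$-module $J$ of finite length, the map $Y\to M$ induces a map
\[
J\otimes_kY^{t\T}\lto(J\otimes_\Lambda M)^{t\T}.
\]
Both sides take short exact sequences in $J$ to cofibre sequences, and we have just shown that the map is an equivalence for $J=k$. Hence it is one for $J=\Lambda$.
\end{proof}

\begin{prop}\label{prop:artin}
In the situation of Lemma~\ref{lem:crystal}, assume that $\cC$ is saturated. Then $M$ is free over $\Lambda\per$ and degenerate.
\end{prop}

\begin{proof}
We compute dimensions over $k$. Put $\ell=\dim_k\Lambda$ and $h=\dim M_0$. Induction on the length shows that $\dim(J\otimes_\Lambda M)\leq h\dim_kJ$ for every $\Lambda$-module $J$ of finite length. Lemma~\ref{lem:crystal} and Proposition~\ref{prop:field} give $\dim M^{t\T}=\ell h$. Thus, by Lemma~\ref{lem:criteria}(ii),
\[
\ell h=\dim M^{t\T}\leq\dim M\leq\ell h .
\]
So $\dim M=\ell h$, and $M$ is degenerate.

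Let $\fm$ be the maximal ideal of $\Lambda$. In the cofibre sequence $\fm\otimes_\Lambda M\to M\to M_0$, the first term has dimension at most $(\ell-1)h$. This forces $\pi_*M\to\pi_*M_0$ to be surjective. Lifting a basis of $\pi_*M_0$, we get a map from a free $\Lambda\per$-module to $M$ whose cofibre $C$ satisfies $k\otimes_\Lambda C=0$. Since $\Lambda$ has finite length, $C=0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The conclusion is stable under base change. So by Proposition~\ref{prop:descend} we may assume that $k$ is finitely generated over $\Q$. Put $M=\HH(\cC/k\per)$. This module is perfect, so each $\pi_nM$ is a finitely generated $k$-module.

Let $\fm$ be a maximal ideal of $k$, and let $j\geq1$. The artinian ring $k/\fm^j$ contains a coefficient field. By Proposition~\ref{prop:artin}, the module $M_{\fm,j}=M\otimes_kk/\fm^j$ is free and degenerate. Let $\hat k$ be the $\fm$-adic completion of $k$. As $M$ is perfect, $M\otimes_k\hat k\simeq\lim_jM_{\fm,j}$. The transition maps induce reduction modulo $\fm^j$ on homotopy groups. Hence
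\[
\pi_nM\otimes_k\hat k\cong\lim_j\pi_nM_{\fm,j}
\]
is free over $\hat k$. Since this holds for every $\fm$, the module $\pi_nM$ is projective, and it injects into $\prod_{\fm,j}\pi_nM_{\fm,j}$. By Lemma~\ref{lem:criteria}(iii) and (i), the action on $M$ is trivial.
\end{proof}

\section{Applications to \textit{K}-theory}

\subsection{The Cartier operator}

Throughout this section $k$ is a field of characteristic zero, and $\cC$ is a saturated $k\per$-linear category. Fix an integer $n$. Let $S\subseteq k$ be a chart and $\cC_A$ a model of $\cC$ over $A=A_S$, as in Lemma~\ref{lem:spread}. Let $\cC_R$ be its base change to $R=S\per$, and put
\[
H=\HH_n(\cC_R/R), \qquad \widetilde H=\HN_n(\cC_R/R).
\]
The $S$-module $H$ is free. By Proposition~\ref{prop:chart}, $\widetilde H$ is free over $S\pow$ with $\widetilde H/t=H$. Extending scalars to $k$ and to $k\pow$ gives $\HH_n(\cC)$ and $\HN_n(\cC)$. For $x\in K_n(\cC_A)$, the cyclotomic trace gives a class in $\pi_n\THH(\cC_A)^{h\T}$. Its images in $\widetilde H$ and $H$ are $\ch(x)$ and $\tr(x)$.

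\begin{lemma}\label{lem:gamma}
For every prime $p$ there is an additive map $\gamma\colon H\to\widetilde H[t^{-1}]/p$ with the following properties.
\begin{enumerate}
\item We have $\gamma(ah)=a^p\gamma(h)$ for $a\in S$ and $h\in H$, and $\gamma$ takes a basis over $S$ to a basis over $(S/p)\lau$.
\item The map $\gamma$ commutes with the action of $A$-linear endofunctors of $\cC_A$.
\item We have $\gamma(\tr(x))=\ch(x)$ for all $x\in K_n(\cC_A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:cartier} to $X=\THH(\cC_A)$, and let $\gamma$ be the map induced on $\pi_n$ by $M\to M\otimes_{R,\phi}R^{tC_p}\simeq M^{tC_p}$. Its target is $\widetilde H[t^{-1}]/p$ by Lemma~\ref{lem:kunneth}. Property (i) holds because $\phi(a)=a^p$ and $\phi(\beta)$ is a unit. Property (ii) is naturality.

For (iii), let $\xi\in\pi_nX^{h\T}$ be the class of $x$, and let $\bar\xi$ be its image in $\pi_nX$. Since $\xi$ comes from topological cyclic homology, $\varphi(\bar\xi)$ is the image of $\xi$ under the canonical map $X^{h\T}\to X^{tC_p}$. Now map to $M^{tC_p}$ and use the last assertion of Theorem~\ref{thm:cartier}.
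\end{proof}

To return to characteristic zero we use the following form of a classical theorem of Kronecker.

\begin{lemma}\label{lem:kronecker}
Let $S$ be a chart and $a\in S$. If $a\in pS$ for all primes $p$, then $a=0$. If $a^p-a\in pS$ for all primes $p$, then $a\in\Q$.
\end{lemma}

\begin{proof}
In the first case $a$ lies in every maximal ideal of the reduced Jacobson ring $S$.

In the second case, the image of $a$ in the residue field of any maximal ideal lies in the prime field. The image of $\Spec(S)\to\Spec(\Z[a])$ contains a non-empty open subset $V$, and each closed point of $V$ is the image of a closed point. So all closed points of $V$ have prime residue fields. This is impossible if $a$ is transcendental. If $a$ is algebraic, it implies that almost all primes split completely in $\Q(a)$. Then $\Q(a)=\Q$ by the Chebotarev density theorem.
\end{proof}

\subsection{Chern characters}

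\begin{proof}[Proof of Theorem~\ref{thmA}]
For (i), choose the chart so that $x$ is defined over $A$. As $H$ injects into $\HH_n(\cC)$, we have $\tr(x)=0$ in $H$. By Lemma~\ref{lem:gamma}(iii), $\ch(x)$ vanishes in $\widetilde H[t^{-1}]/p$ for every $p$. This module contains $\widetilde H/p$. Applying Lemma~\ref{lem:kronecker} to the coefficients of $\ch(x)$ in a basis of $\widetilde H$, we get $\ch(x)=0$.

For (ii), choose classes $x_1,\dots,x_r$ whose traces form a $k$-basis of the $k$-span of $V$. Let $x$ be any further class, and write $\tr(x)=\sum_ia_i\tr(x_i)$ with $a_i\in k$. It suffices to show that the $a_i$ are rational.

Choose the chart so that it contains the $a_i$ and so that $x,x_1,\dots,x_r$ are defined over $A$. After inverting a non-zero minor, the $\tr(x_i)$ are part of a basis of $H$. The relation above holds in $H$. Applying $\gamma$ to it gives
\[
\ch(x)=\sum_ia_i^p\ch(x_i)
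\]
in $\widetilde H[t^{-1}]/p$, and hence in $\widetilde H/p$. Reducing modulo $t$, we obtain $\sum_ia_i\tr(x_i)=\sum_ia_i^p\tr(x_i)$ in $H/p$. So $a_i^p-a_i\in pS$ for every $p$, and Lemma~\ref{lem:kronecker} applies.
\end{proof}

\subsection{Functors}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Choose the chart so that $\Phi$ is defined over $A$.

For (i), let $X$ be the cofibre of $\THH(\cC_A)\to\THH(\cD_A)$. It is a dualizable $\THH(A)$-module. After inverting an element of $S$, the module $M=X\otimes_{\THH(A)}R$ is free, so its action is trivial by Proposition~\ref{prop:chart}. The cokernel of $\HN_n(\cC)\to\HN_n(\cD)$ embeds in $\pi_n(M\otimes_Sk)^{h\T}$. This is a finitely generated free module over the discrete valuation ring $k\pow$, so the cokernel is free.

For (ii), let $\chi\in S[z]$ and $\widetilde\chi\in S\pow[z]$ be the characteristic polynomials of $\Phi$ on $H$ and on $\widetilde H$. Setting $t=0$ in $\widetilde\chi$ gives $\chi$. Let $\chi^{(p)}$ be the polynomial obtained from $\chi$ by raising each coefficient to the $p$-th power. By Lemma~\ref{lem:gamma}(i) and (ii),
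\[
\widetilde\chi\equiv\chi^{(p)}\pmod p
\]
for every prime $p$. The right-hand side does not involve $t$. By Lemma~\ref{lem:kronecker}, neither does $\widetilde\chi$, and so $\widetilde\chi=\chi$. Then $\chi\equiv\chi^{(p)}$ for every $p$, and the coefficients of $\chi$ are rational by the same lemma.
\end{proof}

\section{Applications to excision}

Let $U$ be the universal localizing invariant that commutes with filtered colimits, and let $\Mot$ be its target \cite{BGT13}. It is symmetric monoidal, and $\THH$ factors through a symmetric monoidal colimit preserving functor $\Mot\to\Cyc$, see \cite{BGT14}. By a \emph{motive over $\Q$} we mean a $U(\Q)$-module in $\Mot$. For such a motive $D$, the spectrum $\THH(D)$ is a $\Q$-module with $\T$-action. If $D=U(\cC)$ for a $\Q$-linear category $\cC$, it is $\HH(\cC/\Q)$.

The category $\Mot$ is not compactly generated \cite{Ram}, so the argument of Appendix~\ref{app} does not apply to it. We use instead two theorems from preprints of Efimov, on which the previous sections do not depend.
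\begin{enumerate}
\item[(a)] The symmetric monoidal category $\Mot$ is rigid \cite{Efi25}. In particular, for a commutative algebra $E$ in $\Mot$, the category $\Mod_E(\Mot)$ is dualizable, and its compact objects are exactly its dualizable objects.
\item[(b)] Passing to compact objects commutes with filtered colimits of dualizable stable categories along functors whose right adjoints preserve colimits \cite[\S 1]{Efi24}.
\end{enumerate}

\begin{thm}\label{thm:motives}
If $D$ is a dualizable motive over $\Q$, then the $\T$-action on $\THH(D)$ is trivial.
\end{thm}

\begin{proof}
We have $U(\Q)\simeq\colim_NU(\bS[1/N])$, so the category of $U(\Q)$-modules is the colimit of the categories of $U(\bS[1/N])$-modules. By (a) and (b), $D$ is the base change of a dualizable $U(\bS[1/N])$-module $D_N$ for some $N$.

Take the chart $S=\Z[1/N]$, and let $X$ be the base change of $\THH(D_N)$ along $\THH(\bS[1/N])\to\THH(A_S)$. It is dualizable. After enlarging $N$, the module $M=X\otimes_{\THH(A_S)}S\per$ is free. By Proposition~\ref{prop:chart}, the action on $M\otimes\Q\simeq\THH(D)\otimes_\Q\Q\per$ is trivial. As $\THH(D)$ is an equivariant retract of this module, the map $\pi_*\THH(D)^{h\T}\to\pi_*\THH(D)$ is surjective. A $\Q$-linear section of it trivializes the action.
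\end{proof}

Now consider a pullback square of connective $\E_1$-algebras over $\Q$
\begin{equation}\label{diag:square}\tag{$\square$}
\begin{tikzcd}
B\ar[r]\ar[d] & C\ar[d]\\
B'\ar[r] & C'
\end{tikzcd}
\end{equation}
for which $\pi_0(B'\otimes_BC)\to\pi_0C'$ is an isomorphism. Milnor squares of $\Q$-algebras are examples. Let $D$ be the total fibre of the square obtained by applying $U$. By the main theorem of \cite{LT}, $\Sigma D$ is the fibre of $U(B'\odot_B^{C'}C)\to U(C')$, where $B'\odot_B^{C'}C$ is the ring spectrum constructed there. The following corollary completes the proof of Theorem~\ref{thmC}.

\begin{cor}
If $D$ is dualizable as a motive over $\Q$, then $K$-theory sends \eqref{diag:square} to a pullback square.
\end{cor}

\begin{proof}
Periodic cyclic homology over $\Q$ sends \eqref{diag:square} to a pullback \cite[Corollary~3.11]{LT}, which means that $\THH(D)^{t\T}=0$. The action is trivial by Theorem~\ref{thm:motives}, so $\THH(D)=0$. Hence negative cyclic homology sends \eqref{diag:square} to a pullback. So does the fibre of the rational Chern character \cite[Corollary~3.9]{LT}, and therefore so does rational $K$-theory.

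The map $B'\otimes_BC\to C'$ is an equivalence modulo every integer $m>0$, as both sides are rational. By \cite[Theorem~2.8]{LT}, $K$-theory with coefficients in $\Z/m$ sends \eqref{diag:square} to a pullback as well. Thus the total fibre in $K$-theory is a rational spectrum with vanishing rationalization, and so it is zero.
\end{proof}

\appendix

\section{Spreading out saturated categories}\label{app}

The following is due to To\"en \cite{Toe} for discrete rings; see \cite[\S 2]{Mat} for ring spectra. We include a proof to make clear that no connectivity is involved.

\begin{prop}\label{prop:descend}
Let $R=\colim_iR_i$ be a filtered colimit of $\E_\infty$-rings. Any finite collection of saturated $R$-linear categories, functors between them, and classes in their $K$-groups is obtained by base change from such a collection over some $R_i$.
\end{prop}

\begin{proof}
On $\Cat^R$, the functors $\cC\mapsto\cC^\simeq$ and $\cC\mapsto\Fun(\Delta^1,\cC)^\simeq$ preserve filtered colimits, and the second one is conservative. They are corepresented by the unit $\Perf(R)$ and by the dualizable object $\cG_R=\Fun(\Delta^1,\Perf(R))$. So the unit is compact, every dualizable object is compact, and the compact objects are generated by $\cG_R$ under finite colimits and retracts. It follows that compact objects are stable under tensor products and under base change. We claim that the symmetric monoidal functor
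\[
\colim_i\,(\Cat^{R_i})^\omega\lto(\Cat^R)^\omega
\]
is an equivalence.

For $\cD\in\Cat^{R_i}$ we have $\cD\otimes_{R_i}R\simeq\colim_j\cD\otimes_{R_i}R_j$. Mapping a compact object into this colimit shows that the functor is fully faithful. It preserves finite colimits, and its source has finite colimits and is idempotent complete, since both properties pass to filtered colimits of $\infty$-categories \cite[\S\S 4.4.5, 5.5.7]{HTT}. Its image contains $\cG_R$, so it is essentially surjective.

A duality datum consists of two objects, two morphisms, and two homotopies. It therefore descends to some $R_i$, as does any functor between compact objects. Classes in $K$-groups descend because $K$-theory commutes with the colimit $\cD\otimes_{R_i}R\simeq\colim_j\cD\otimes_{R_i}R_j$.
\end{proof}

\end{document}
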